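\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\def\S{\mathbb S}
\def\R{\mathbb R}
\def\J{\mathcal J}
\def\p{\partial}
\def\eps{\epsilon}
\def\Om{\Omega}
\def\rk{\operatorname{rk}}

\begin{document}

\title[Flow by Gauss curvature for arbitrary measures]{Flow by Gauss curvature for arbitrary measures:\\ convergence and canonical degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic behaviour of the contracting flow with speed $fr^\alpha K$ in $\R^{n+1}$, $0\le\alpha\le n+1$, when $f$ is replaced by any measure not concentrated on a closed hemisphere. For $\alpha<n+1$ the data are origin-symmetric. The normalised flow is precompact exactly when the associated Aleksandrov, dual or logarithmic Minkowski problem is solvable. Otherwise it degenerates in a way dictated by the measure. For $\alpha<n+1$ it collapses along a flag of subspaces, at explicit rates, and its affine limits are products of solutions of lower dimensional Minkowski problems. For $\alpha=n+1$ its blow-ups form a nested family of convex cones, which we characterise variationally. The main tool is a monotone relative entropy.
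\end{abstract}

\maketitle

\section{Introduction}

Firey \cite{Fi} proposed contraction by Gauss curvature as a model for a stone worn by impacts arriving uniformly from all directions. Every convex stone ends as a round point \cite{An99,GN,BCD}. When the impacts are not uniform the flow is anisotropic, and its self-similar solutions solve a Minkowski problem. Flows have therefore become a standard way of solving such problems \cite{An00,ChW,BG}.

Write $N=n+1$. Li, Sheng and Wang \cite{LSW} studied the flow of convex hypersurfaces
\begin{equation}\label{flow}
\frac{\p X}{\p t}=-f(\nu)\,r^\alpha K\,\nu ,
\end{equation}
where $K$ is the Gauss curvature, $\nu$ the outer normal, $r=|X|$, and $f$ is smooth and positive. Put $q=N-\alpha$. They proved that the normalised flow converges to a solution of the $q$-th dual Minkowski problem of Huang, Lutwak, Yang and Zhang \cite{HLYZ} in three cases: $q<0$; $q=0$, if $f$ satisfies Aleksandrov's condition; and $q>0$, if the data are origin-symmetric.

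Minkowski problems are posed for measures, and for $0\le q\le N$ they are not always solvable. For $q>0$ the obstruction is concentration on subspaces \cite{BLYZ13,BHP,BLYZZ}, which no density can exhibit. For $q=0$ it already occurs for smooth $f$, and it is observed in \cite{LSW} that the ratio $\max r/\min r$ is then unbounded. In this paper we describe what the flow does for every measure, whether or not there is a solution for it to converge to.

Let $\sigma$ be the uniform probability measure on $\S^n$. All our convex bodies contain the origin in their interior. For such a body $\Om$, let $u=u_\Om$ and $r=r_\Om$ be the support and radial functions, and let $\nu_\Om(\xi)$ be the outer normal at $r(\xi)\xi$, which is unique for almost every $\xi$. Set
$$W_q(\Om)=\int r^q\,d\sigma,\qquad C_q(\Om,\omega)=\frac1{W_q(\Om)}\int_{\nu_\Om^{-1}(\omega)}r^q\,d\sigma .$$
Thus $C_q(\Om)$ is the $q$-th dual curvature measure, normalised to mass one. The equation
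\begin{equation}\label{mink}
C_q(L)=\mu
\end{equation}
is the Aleksandrov problem for $q=0$ and the logarithmic Minkowski problem for $q=N$. If $\mu=f\sigma$, the flow \eqref{flow} of the enclosed bodies $\Om_t$ reads
\begin{equation}\label{flowmu}
-W_q(\Om_t)\,(\p_t\log u)\,C_q(\Om_t)=\mu .
\end{equation}
Definition \ref{defn} gives a meaning to \eqref{flowmu} for general $\mu$ and $\Om_0$. Our standing assumption is the following.

\medskip\noindent
{\bf (A)} {\it $0\le q\le N$, and $\mu$ is a Borel probability measure on $\S^n$ which is not concentrated on a closed hemisphere. If $q>0$, then $\mu$ is even and all convex bodies considered are origin-symmetric.}
\medskip

Let $T=W_q(\Om_0)/q$ and $\tau=\frac1q\log\frac T{T-t}$ if $q>0$, and let $T=\infty$ and $\tau=t$ if $q=0$. We write $\Om(\tau)$ for the solution at the normalised time $\tau$.

\begin{theorem}\label{thmA}
Assume {\rm(A)}. For every convex body $\Om_0$, the flow \eqref{flowmu} has a unique solution on $[0,T)$, depending continuously on $\mu$ and $\Om_0$. The bodies $e^\tau\Om(\tau)$ stay between two fixed balls centred at the origin if and only if \eqref{mink} has a solution. In that case all their limits as $\tau\to\infty$ solve \eqref{mink}, and if $q<N$ they converge.
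\end{theorem}

The functional used in \cite{LSW} is, up to normalisation,
$$\J_\mu(\Om)=\int\log u\,d\mu-\Phi_q(\Om),\qquad \Phi_q=\frac1q\log W_q,\quad \Phi_0=\int\log r\,d\sigma .$$
It is in general unbounded below when \eqref{mink} has no solution. We use instead the relative entropy $H(\mu|\mu')=\int\log\frac{d\mu}{d\mu'}\,d\mu$, which is $+\infty$ unless $\mu\ll\mu'$.

\begin{theorem}\label{thmB}
Assume {\rm(A)}. For every convex body $L$, with $\mu'=C_q(L)$, and every $\tau>0$,
\begin{equation}\label{rate}
H\big(\mu\,|\,C_q(\Om(\tau))\big)\le H(\mu|\mu')+\frac{\J_{\mu'}(\Om_0)-\J_{\mu'}(L)}{\tau}.
\end{equation}
Moreover the left hand side is non-increasing in $\tau$, and it converges to $\inf_L H(\mu|C_q(L))$.
\end{theorem}

We next describe the degeneration for $q>0$. For a subspace $E\subset\R^N$ write $\mu(E)=\mu(E\cap\S^n)$ and $\rk E=\min\{\dim E,q\}/q$. Starting from $E_0=\{0\}$, let $E_i$ maximise the slope
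$$\frac{\mu(E)-\mu(E_{i-1})}{\rk E-\rk E_{i-1}}$$
among the subspaces $E\supsetneq E_{i-1}$, and be minimal under inclusion with this property. Call the maximal slope $\theta_i$. As we check in Section 2, this produces
$$\{0\}=E_0\subset E_1\subset\cdots\subset E_m=\R^N,\qquad \theta_1\ge\cdots\ge\theta_m>0,$$
with $\dim E_{m-1}<q$. Let $G_i=E_i\cap E_{i-1}^\perp$, let $P_i$ be the orthogonal projection onto $G_i$, and put
$$q_i=\dim G_i\quad(i<m),\qquad q_m=q-\dim E_{m-1}.$$
Let $\mu_i$ be the image of $\mu|_{E_i\setminus E_{i-1}}$ under $x\mapsto P_ix/|P_ix|$, normalised to mass one. Let $\mathcal S_i$ be the set of symmetric bodies $L\subset G_i$ with $C_{q_i}(L)=\mu_i$ and $W_{q_i}(L)=1$, both computed in $G_i$. For $i<m$ this is a logarithmic Minkowski problem. Finally let
$$\tilde\mu=\theta_i^{-1}\mu\quad\text{on } E_i\setminus E_{i-1}.$$

\begin{theorem}\label{thmC}
Assume {\rm(A)} and $q>0$. For every $\Om_0$ the following hold as $\tau\to\infty$.
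\begin{itemize}
\item[(i)] $C_q(\Om(\tau))\to\tilde\mu$ in total variation, and
$$\inf_L H(\mu|C_q(L))=\sum_i\frac{q_i}{q}\,\theta_i\log\theta_i .$$
\item[(ii)] $\tau^{-1}\log u(x,\tau)\to-\theta_i$ for every unit vector $x\in E_i\setminus E_{i-1}$.
\item[(iii)] There are linear maps $A_\tau$ such that the Hausdorff distance from $A_\tau\Om(\tau)$ to the compact set $\{L_1\times\cdots\times L_m:\ L_i\in\mathcal S_i\}$ tends to zero. The transpose $A_\tau^T$ preserves each $E_i$ and acts on $E_i/E_{i-1}$ as a positive scalar.
\end{itemize}
\end{theorem}

For example, let $N=3$ and $1<q\le3$, and let a fraction $a\in[1/q,1)$ of the impacts come from the two poles, the rest being uniform. Then every symmetric stone becomes a coin. Its thickness is $(T-t)^{a+o(1)}$, its radius is $(T-t)^{(1-a)/(q-1)+o(1)}$, and its affine limit is a round cylinder.

For $q=0$ no symmetry is assumed, and cones take the place of subspaces. For a closed convex cone $\Gamma\subset\R^N$, with polar cone $\Gamma^\circ$, and for $s>0$, set
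$$Q_s(\Gamma)=\mu(\Gamma^\circ)+s\,\sigma(\Gamma)-1 .$$
The cones $\{0\}$ and $\R^N$ are allowed. Aleksandrov's condition says that $Q_1<0$ for all other cones.

\begin{theorem}\label{thmD}
Assume {\rm(A)} and $q=0$. For all but countably many $s>0$, the functional $Q_s$ has a unique maximiser $\Gamma_s$. These cones increase with $s$. For each such $s$ and every $\Om_0$,
$$e^{st}\Om_t\to\Gamma_s\quad\text{locally in the Hausdorff distance as } t\to\infty .$$
In particular $t^{-1}\log(\max r/\min r)\to\theta_+-\theta_-$, where
$$\theta_-=\inf_{\sigma(\Gamma)>0}\frac{1-\mu(\Gamma^\circ)}{\sigma(\Gamma)},\qquad \theta_+=\sup_{\Gamma\ne\R^N}\frac{\mu(\Gamma^\circ)}{1-\sigma(\Gamma)} .$$
\end{theorem}

Theorem \ref{thmD} applies to the smooth flow \eqref{flow} with any positive $f$. If $n\ge2$ and $\p\Gamma_s\cap\S^n$ is smooth and uniformly convex, the first variation of $Q_s$ shows that its Gauss curvature in $\S^n$ is $s/f(\nu)$. So when the Aleksandrov problem cannot be solved, the flow is led to the Minkowski problem in the sphere \cite{Ge}.

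Theorem \ref{thmC} is the counterpart, for Minkowski problems, of the convergence of the Yang--Mills flow to the graded object of the Harder--Narasimhan--Seshadri filtration \cite{AB,DW,Si}, and our flag is modelled on that filtration. The closest results for curvature flows that we know concern polygons in the plane. There Stancu \cite{St} solved the discrete logarithmic problem by a crystalline flow, and Andrews \cite{An02} found degenerate limits. Our notion of solution is suggested by the transport map of Bogachev and Kolesnikov \cite{BK}. The proof of \eqref{rate} adapts L\'eger's analysis of the Sinkhorn algorithm \cite{Le}, and Theorem \ref{thmD} has a finite analogue in matrix scaling \cite{HHS}.

We point out three limitations. First, for $q>0$ we use the logarithmic Brunn--Minkowski inequality, conjectured in \cite{BLYZ12} and proved in the recent preprint \cite{OA}. The results for $q=0$ do not depend on it. Second, we do not prove uniqueness for the logarithmic Minkowski problem, so (iii) gives convergence to a set of products. This set is a single body whenever the logarithmic problems involved have unique solutions, as they do in dimensions at most two \cite{BLYZ12}. Third, we do not treat $q>N$. In that range even solutions of \eqref{mink} need not be unique \cite{XY}.

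In Section 2 we construct the flow and collect the inequalities we need. Section 3 contains the entropy estimates, and Section 4 shows how the curvature measure controls the shape of a body. Theorems \ref{thmB} and \ref{thmC} are proved in Section 5, and Theorems \ref{thmD} and \ref{thmA} in Section 6.

\section{Preliminaries}

We refer to \cite{Sc} for convex geometry. The measure $C_q(\Om)$ is weakly continuous in $\Om$. The entropy $H$ is jointly convex and weakly lower semicontinuous. We also use the following four results.

\medskip\noindent
{\bf (F1)} \cite{Al}. A probability measure $\mu$ equals $C_0(L)$ for some $L$ if and only if $Q_1(\Gamma)<0$ for all $\Gamma\ne\{0\},\R^N$. The body $L$ is unique up to dilation.

\medskip\noindent
{\bf (F2)} \cite{BLYZ13,HLYZ,BHP,Zh,BLYZZ}. Let $0<q\le N$ and let $\mu$ be an even probability measure. If $\mu(E)<\rk E$ for all subspaces $E\ne\{0\},\R^N$, then \eqref{mink} has a symmetric solution. For $q<N$ this condition is also necessary. For $q=N$, if there is a symmetric solution, then $\mu(E)\le\rk E$ for all $E$, and $\R^N=F_1\oplus\cdots\oplus F_k$, where $\mu(F_i)=\rk F_i$ and the inequality is strict for the nonzero proper subspaces of each $F_i$.

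\medskip\noindent
{\bf (F3)} \cite{OA}. For symmetric bodies $\Om,L$ and $0<\lambda<1$, the body
$$[\Om,L]_\lambda=\{y:\ y\cdot x\le u_\Om(x)^{1-\lambda}u_L(x)^\lambda\ \ \forall\,x\in\S^n\}$$
has volume at least $|\Om|^{1-\lambda}|L|^\lambda$.

\medskip\noindent
{\bf (F4)} \cite{LSW}. Assume (A). If $\mu=f\sigma$ with $f$ smooth and positive, and $\p\Om_0$ is smooth and uniformly convex, then \eqref{flow} has a smooth, uniformly convex solution on $[0,T)$.

\medskip
For $q>0$, (F4) is \cite[Theorem 4.1]{LSW}. For $q=0$, comparison with spheres bounds $u$ above and below on finite time intervals, and then the curvature estimates \cite[Lemmas 4.1 and 4.2]{LSW} apply.

Let $\rho$ be the measure $|y|^{-\alpha}dy/|\S^n|$ on $\R^N$. In polar coordinates $d\rho=r^{q-1}dr\,d\sigma$.

\begin{definition}\label{defn}
A decreasing, continuous family of convex bodies $\Om_t$, $0\le t<T$, is a solution of \eqref{flowmu} if there is a Borel measure $\pi$ on
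$$\{(y,x,t):\ y\in\Om_t,\ x\in\S^n,\ y\cdot x=u(x,t)\}$$
with the following properties. Its $(x,t)$-marginal is $\mu\times dt$, and for each $s$ the $y$-marginal of $\pi|_{\{t\le s\}}$ is $\rho|_{\Om_0\setminus\Om_s}$.
\end{definition}

In words, the material removed by impacts from a set $\omega$ of directions has mass $\mu(\omega)$ per unit time. For a smooth solution, $\p_t\log r(\xi)=\p_t\log u(\nu_{\Om_t}(\xi))$. Hence \eqref{flowmu} shows that the image of $\mu\times dt$ under the inverse Gauss maps is such a measure $\pi$. For every solution, $\rho(\Om_s\setminus\Om_t)=t-s$, and therefore
\begin{equation}\label{Phi}
\Phi_q(\Om(\tau))=\Phi_q(\Om_0)-\tau .
\end{equation}

\begin{lemma}\label{comparison}
If $\Om_t,\Om'_t$ are solutions for the same $\mu$ and $\Om_0\subset\Om_0'$, then $\Om_t\subset\Om'_t$ as long as both exist.
\end{lemma}

\begin{proof}
Fix $\lambda>1$ and $t_1$ with $\lambda t_1<T$. Let
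$$U=\{(x,t):\ t<t_1,\ u(x,\lambda t)>u'(x,t)\},\qquad V=\bigcup_{t<t_1}(\Om_{\lambda t}\setminus\Om_t'),$$
and let $|U|$ be the $\mu\times dt$ measure of $U$. Note that $V\subset\Om'_0\setminus\Om'_{t_1}$, so $\rho(V)<\infty$.

If $(x,t)\in U$, every point of $\p\Om_{\lambda t}$ with normal $x$ lies in $V$. Using $\pi$ we get $\lambda|U|\le\rho(V)$.

Conversely, let $y\in V$ be a point of $\p\Om'_t$ with normal $x$. Then $y\in\Om_{\lambda t'}\setminus\Om'_{t'}$ for some $t'<t_1$, and necessarily $t<t'$. Discard the $\rho$-null union of the boundaries $\p\Om_s$ with $s$ rational. Then $y$ is an interior point of $\Om_{\lambda t}$, so $(x,t)\in U$. Using $\pi'$ we get $\rho(V)\le|U|$.

Hence $\rho(V)=0$. By convexity $\Om_{\lambda t}\subset\Om'_t$ for $t<t_1$. Now let $\lambda\to1$.
\end{proof}

\begin{lemma}\label{existence}
Under {\rm(A)} there is a unique solution. If $\mu_j\to\mu$ weakly and $\Om_0^j\to\Om_0$, the corresponding solutions converge to it locally uniformly on $[0,T)$.
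\end{lemma}

\begin{proof}
Suppose that the solutions $\Om^j_t$ exist, and fix $t_1<T$. For $t\le t_1$ and large $j$ they lie in a fixed ball, and $\Phi_q(\Om_t^j)\ge-C$ by \eqref{Phi}. It follows that they contain a fixed ball about the origin. Indeed, suppose $u(x)=\eps$. If $q>0$, the body lies in a slab of width $2\eps$, so $W_q$ is small. If $q=0$, then $r(\xi)\le\eps/(\xi\cdot x)$ on a hemisphere, so $\Phi_0\le\frac12\log\eps+C$.

The bodies are nested and $\rho(\Om^j_s\setminus\Om^j_t)=t-s$, so the families are equicontinuous. Along a subsequence they converge, and so do the measures $\pi_j$. The conditions of Definition \ref{defn} pass to the limit, which is unique by Lemma \ref{comparison}. Existence follows by taking smooth data and using (F4).
\end{proof}

We next derive a Minkowski inequality. The passage from volume to a weighted volume follows a standard pattern, compare \cite{Sa}. The uniqueness statement is proved for the plane in \cite{XY}, and uniqueness is the subject of an unpublished manuscript quoted in \cite{LSX}. We do not claim it as new.

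\begin{lemma}\label{minkowski}
Under {\rm(A)}, for all convex bodies $\Om$ and $L$,
\begin{equation}\label{M}
\Phi_q(L)-\Phi_q(\Om)\le\int\log\frac{u_L}{u_\Om}\,dC_q(\Om).
\end{equation}
If $0<q<N$ and $C_q(\Om)=C_q(L)$, then $L$ is a dilate of $\Om$.
\end{lemma}

\begin{proof}
For $q=0$, integrate the logarithm of $r_L(\xi)/r_\Om(\xi)\le(u_L/u_\Om)(\nu_\Om(\xi))$.

Let $q>0$. Denote the unit ball by $B_0$, and let $B$ be a symmetric body. Put $W(\Om,B)=\int r_\Om^q\,r_B^\alpha\,d\sigma$. For $\alpha>0$ this is a constant multiple of $\int_\R|\Om\cap e^sB|\,e^{-\alpha s}ds$. We have
$$[\Om\cap e^{s_0}B_0,\ L\cap e^{s_1}B]_\lambda\subset[\Om,L]_\lambda\cap e^{(1-\lambda)s_0+\lambda s_1}[B_0,B]_\lambda .$$
So (F3) and the Pr\'ekopa--Leindler inequality in $s$ give the first of the inequalities
\begin{align*}
W_q(\Om)^{1-\lambda}W(L,B)^\lambda&\le W([\Om,L]_\lambda,[B_0,B]_\lambda)\\
&\le\int r_\Om^q\Big(\frac{u_L}{u_\Om}\circ\nu_\Om\Big)^{q\lambda}u_B^{\alpha\lambda}\,d\sigma .
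\end{align*}
For $\alpha=0$ it is (F3) itself. The second comes from testing the definitions of the two bodies with $x=\nu_\Om(\xi)$ and $x=\xi$. Equality holds at $\lambda=0$, and differentiation there yields
\begin{equation}\label{M2}
\log\frac{W(L,B)}{W_q(\Om)}\le q\int\log\frac{u_L}{u_\Om}\,dC_q(\Om)+\frac{\alpha}{W_q(\Om)}\int r_\Om^q\log u_B\,d\sigma .
\end{equation}
The choice $B=B_0$ gives \eqref{M}.

Now suppose $\alpha>0$, $C_q(\Om)=C_q(L)$ and $W_q(\Om)=W_q(L)=1$. By \eqref{M}, used in both directions, the first integral in \eqref{M2} vanishes. Take $u_B=1+\eps\chi$ with $\chi$ smooth and even, so that $r_B=1+\eps\chi+O(\eps^2)$. Letting $\eps\to0$ from both sides we obtain $\int r_L^q\chi\,d\sigma=\int r_\Om^q\chi\,d\sigma$. Hence $L=\Om$.
\end{proof}

We conclude this section with the properties of the flag. As long as $\dim E_{i-1}<q$, the subspace $E_i$ exists, because $\mu(E)$ is upper semicontinuous on each Grassmannian. A proper subspace of dimension at least $q$ has a smaller slope than $\R^N$, by (A). So the construction ends with $E_m=\R^N$, $\dim E_{m-1}<q$ and $\theta_m>0$. If we had $\theta_{i+1}>\theta_i$, then $E_{i+1}$ would have a larger slope over $E_{i-1}$ than $E_i$, which is impossible. By construction
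\begin{equation}\label{masses}
\tilde\mu(E_i)=\rk E_i,\qquad\sum_i q_i\theta_i=q .
\end{equation}
The minimality of $E_i$, applied to $E_{i-1}\oplus F$, gives
\begin{equation}\label{stable}
\mu_i(F)<\min\{\dim F,q_i\}/q_i\qquad\text{for }\{0\}\ne F\subsetneq G_i .
\end{equation}
Finally, for any subspace $E$ the spaces $F_i=P_i(E\cap E_i)$ satisfy $\sum\dim F_i=\dim E$. Therefore $\tilde\mu(E)\le\sum_i\frac{q_i}q\mu_i(F_i)\le\dim E/q$, that is,
\begin{equation}\label{semistable}
\tilde\mu(E)\le\rk E .
\end{equation}

\section{A priori estimates I}

Here we estimate the entropy and the rate at which the support function decays. For a smooth solution let $c$ be the density of $C_q(\Om(\tau))$ with respect to $\sigma$, and let $z=f/c$. Then
\begin{equation}\label{z}
\p_\tau\log u=-z,\qquad H(\tau):=H\big(\mu|C_q(\Om(\tau))\big)=\int\log z\,d\mu .
\end{equation}

\begin{lemma}\label{entropy}
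Along a smooth solution $H'(\tau)\le0$. If $\mu'$ is a probability measure with a smooth positive density, then
\begin{equation}\label{smoothrate}
\tau\big(H(\tau)-H(\mu|\mu')\big)\le\J_{\mu'}(\Om_0)-\J_{\mu'}(\Om(\tau)).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{M} in both directions to the solution at two times, and add the results:
$$\int(\log u_2-\log u_1)(c_2-c_1)\,d\sigma\le0 .$$
Letting the two times come together, we get $\int z\,\p_\tau c\,d\sigma\ge0$. Hence $H'=-\int z\,\p_\tau c\,d\sigma\le0$.

Put $z'=d\mu/d\mu'$. By \eqref{Phi}, \eqref{z} and the inequality $1-a\le-\log a$,
$$\frac d{d\tau}\J_{\mu'}(\Om(\tau))=\int\Big(1-\frac z{z'}\Big)d\mu\le H(\mu|\mu')-H(\tau).$$
Integrate this and use the monotonicity of $H$.
\end{proof}

For a given smooth body, a suitable choice of $\mu$ makes $z$ proportional to any prescribed smooth positive function, even if $q>0$. So the monotonicity of $H$ for all data is exactly the infinitesimal form of \eqref{M}.

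\begin{lemma}\label{decay}
For every solution, every Borel set $\omega\subset\S^n$ and every $a>0$,
$$\int_\omega\log\frac{u(\cdot,\tau)}{u(\cdot,0)}\,d\mu\le\int_0^\tau\Big(a^2C_q(\Om(\tau'),\omega)-2a\,\mu(\omega)\Big)d\tau' .$$
\end{lemma}

\begin{proof}
For a smooth solution we have $-z\le a^2/z-2a$ and $z^{-1}\mu=C_q$. This gives the inequality with the indicator of $\omega$ replaced by any continuous function $\chi\ge0$. In that form it passes to the limit by Lemma \ref{existence}. It is then an inequality between measures, so it holds for Borel sets.
\end{proof}

\section{A priori estimates II}

Throughout this section $q>0$. We show that a body whose curvature measure is close to $\tilde\mu$ is affinely close to a product.

Since we will apply linear maps, we allow more general weights. A {\it weight} is a function $w(y)=|By|^{-\alpha}$, where $B$ is linear and $\dim\ker B<q$. For $q=N$ we take $w=1$. A weight is locally integrable. Define the probability measure
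$$C^w(\Om,\omega)=\frac{\int_{\{y\in\p\Om:\ \nu\in\omega\}}(y\cdot\nu)\,w\,d\mathcal H^n}{q\int_\Om w\,dy}.$$
It is the fraction of the $w$-mass of $\Om$ that lies in the cone over the boundary points with normal in $\omega$. For $B=I$ it equals $C_q(\Om)$. For invertible $A$, the measure $C^{w\circ A^{-1}}(A\Om)$ is the image of $C^w(\Om)$ under $x\mapsto A^{-T}x/|A^{-T}x|$. We denote this operation by $A^{-T}_\#$.

For $B=I$, part (a) of the next lemma is due to \cite{BLYZ13,BHP}. We need it for degenerate $B$ as well.

\begin{lemma}\label{split}
Let $\Om$ be symmetric and let $E$ be a subspace of dimension $d$, $0<d<N$.
\begin{itemize}
\item[(a)] $C^w(\Om,E)\le d/q$. If equality holds, then $\Om=\Om'+(\Om\cap E^\perp)$, where $\Om'$ is a symmetric body in a subspace complementary to $E^\perp$. If moreover $q<N$, then $B\Om'=\{0\}$.
\item[(b)] If $w$ is invariant under translations by $E^\perp$, then $C^w(\Om,E)\le1-(N-d)/q$.
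\end{itemize}
\end{lemma}

\begin{proof}
Let $D$ be the projection of $\Om$ to $E$. Let $g(y)$ be the integral of $w$ over the fibre $\Om\cap(y+E^\perp)$, and let $d\gamma=(y\cdot\nu)\,d\mathcal H^{d-1}$ on the relative boundary $\p D$. Up to a null set, the points of $\p\Om$ with normal in $E$ are those lying above $\p D$. Hence
\begin{equation}\label{fibre}
q\,C^w(\Om,E)=\int_{\p D}g\,d\gamma\,\Big/\int_{\p D}\int_0^1g(\lambda y)\lambda^{d-1}d\lambda\,d\gamma .
\end{equation}
Let $a(y)$ be the volume of the fibre of $\Om$ over $y$, and $a_t(y)$ that of the fibre of $\Om\cap\{|B\cdot|\le t\}$. Both bodies are symmetric. By the Brunn--Minkowski inequality, $a$ and $a_t$ are non-increasing along rays from the origin. We have $g=a$ if $q=N$, and $g=\alpha\int_0^\infty a_t\,t^{-\alpha-1}dt$ otherwise. So $g(\lambda y)\ge g(y)$, and the inequality in (a) follows from \eqref{fibre}. In case (b) we have $g=wa$, so $g(\lambda y)\ge\lambda^{-\alpha}g(y)$. Then \eqref{fibre} is at most $d-\alpha$, which proves (b).

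Suppose that equality holds in (a). Then $a$, and $a_t$ for almost every $t$, are constant along almost every ray in $D$. These functions are continuous in the interior of $D$, so they are constant there. By the equality case of the Brunn--Minkowski inequality, the fibres of $\Om$ are translates of $\Om''=\Om\cap E^\perp$, with centres depending linearly on $y$. This is the asserted decomposition.

Let $q<N$, and let $t_0=|By_0|$ be the maximum of $|B\cdot|$ on $\Om''$. For almost every $t>t_0$ we have $a_t=a_t(0)=a$, so $|B\cdot|\le t_0$ on $\Om$. For $y'\in\Om'$ this gives $|By_0\pm By'|\le|By_0|$, whence $By'=0$.
\end{proof}

Let $\mathcal A$ be the group of linear maps whose transposes preserve each $E_i$ and act on each $E_i/E_{i-1}$ as a positive scalar.

\begin{lemma}\label{compact}
Let $\Om_j$ be symmetric bodies with $C_q(\Om_j)\to\tilde\mu$ in total variation. Then for large $j$, with $C$ depending only on $\mu$, $q$ and $n$,
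\begin{equation}\label{far}
W_q(\Om_j)\le C(\max r_{\Om_j})^{-\alpha}|\Om_j| .
\end{equation}
Along a subsequence there are $A_j\in\mathcal A$ such that $A_j\Om_j\to L_1\times\cdots\times L_m$ with $L_i\in\mathcal S_i$.
\end{lemma}

\begin{proof}
{\it Step 1: the limiting weight.} By (A) there is $\eps>0$ such that $\tilde\mu\{|x\cdot e|>\eps\}>2\eps$ for all unit vectors $e$. Let $R_j=\max r_{\Om_j}$, attained in the direction $e_j$. A boundary point of $\Om_j$ whose normal satisfies $|x\cdot e_j|>\eps$ has distance at least $\eps R_j$ from the origin. So for large $j$,
$$\eps\,W_q(\Om_j)\le\int_{\{r\ge\eps R_j\}}r^q\,d\sigma\le(\eps R_j)^{-\alpha}\int r^N d\sigma ,$$
which is \eqref{far}.

By John's theorem there are linear maps $A_j$ such that $A_j\Om_j$ lies between the balls of radii $1$ and $\sqrt N$. After composing with an orthogonal map, we may assume that $A_j^T$ preserves each $E_i$. Pass to a subsequence such that
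$$A_j\Om_j\to L,\qquad B_j:=A_j^{-1}/\|A_j^{-1}\|\to B .$$
The norm $\|A_j^{-1}\|$ is comparable to $R_j$, so \eqref{far} says that $\int_{A_j\Om_j}|B_jy|^{-\alpha}dy\le C$. By Fatou's lemma $w=|By|^{-\alpha}$ is locally integrable. For $\alpha>0$ this means $\operatorname{rank}B>\alpha$, so $w$ is a weight. The singular values of $B_j$ converge to those of $B$. Hence the functions $|B_jy|^{-\alpha}$ are locally bounded in $L^p$ for some $p>1$, and converge to $w$ in $L^1_{\rm loc}$. Since the normals also converge almost everywhere, $(A_j^{-T})_\#C_q(\Om_j)\to C^w(L)$ weakly. By our hypothesis,
\begin{equation}\label{weak}
(A_j^{-T})_\#\tilde\mu\to C^w(L)\quad\text{weakly}.
\end{equation}

{\it Step 2: splitting.} By \eqref{masses} and \eqref{weak}, $C^w(L,E_i)\ge\dim E_i/q$ for $i<m$. If $m>1$, equality therefore holds in Lemma \ref{split}(a) for $E=E_{m-1}$. Compose all $A_j$ with a fixed shear $y\mapsto y+Sy$, where $S$ vanishes on $G_m$ and takes values in $G_m$. We can thus arrange that $L=L'\times L_m$, with $L'\subset E_{m-1}$ and $L_m\subset G_m$, and that $w$ depends only on $P_my$.

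The restriction of $C^w(L)$ to $E_{m-1}$ is now $\dim E_{m-1}/q$ times the normalised cone volume measure of $L'$. So we may repeat the argument in $E_{m-1}$, with weight $1$. After $m-1$ shears,
$$L=L_1\times\cdots\times L_m,\qquad C^w(L)=\sum_i\frac{q_i}q\,\gamma_i ,$$
with $L_i\subset G_i$. Here $\gamma_i=C_{q_i}(L_i)$ for $i<m$, and $\gamma_m=C^w(L_m)$, all computed in $G_i$. Note that $\dim G_m-q_m=\alpha$, so $w|_{G_m}$ is a weight for the index $q_m$.

{\it Step 3: the factors.} Any weak limit of $(A_j^{-T})_\#(\tilde\mu|_{E_i})$ is supported in $E_i$, has mass $\rk E_i$, and is at most $C^w(L)$. So it equals $C^w(L)|_{E_i}$. Taking differences,
$$(A_j^{-T})_\#\big(\tilde\mu|_{E_i\setminus E_{i-1}}\big)\to\frac{q_i}q\gamma_i .$$
The limit is carried by $G_i$, and $x\mapsto P_ix/|P_ix|$ is continuous near $G_i\cap\S^n$. Writing $D_{j,i}=P_iA_j^{-T}|_{G_i}$ for the diagonal blocks, we conclude that
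\begin{equation}\label{blocks}
(D_{j,i})_\#\mu_i\to\gamma_i .
\end{equation}

Pass to a subsequence with $D_{j,i}/\|D_{j,i}\|\to D_i$. We claim that $D_i$ is invertible. Suppose that $k=\dim\ker D_i>0$, and let $F$ be the image of $D_i$. If $i<m$ or $q=N$, the weight on $G_i$ is $1$ and $k<q_i$. If $i=m$ and $q<N$, then $B|_{G_m}$ is a nonzero multiple of $D_m^T$. In this case $w$ is invariant under $G_m\cap F^\perp$, and again $k<q_m$ because $w|_{G_m}$ is a weight. In both cases Lemma \ref{split}(b) gives $\gamma_i(F)\le1-k/q_i$. On the other hand, \eqref{blocks} and \eqref{stable} give
$$\gamma_i(F)\ge1-\mu_i(\ker D_i)>1-k/q_i .$$
This contradiction proves the claim.

We may therefore compose $A_j$ with a sequence of block diagonal maps, converging to an invertible map, so that $A_j\in\mathcal A$. Then $w$ is a multiple of $|P_my|^{-\alpha}$, and \eqref{blocks} becomes $C_{q_i}(L_i)=\mu_i$. A final dilation of each factor gives $L_i\in\mathcal S_i$.
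\end{proof}

By \eqref{stable}, the flag of $\mu_i$ in $G_i$ has length one. So Lemma \ref{compact}, applied in $G_i$, shows that $\mathcal S_i$ is compact. It is nonempty by (F2).

\section{Proofs of Theorems \ref{thmB} and \ref{thmC}}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $k_j$ be probability measures on $SO(N)$ with smooth positive densities, converging to the point mass at the identity. Let $\mu_j$ and $\mu'_j$ be the $k_j$-averages of the rotations of $\mu$ and $\mu'$. They have smooth positive densities, which are even if $q>0$. By convexity, $H(\mu_j|\mu'_j)\le H(\mu|\mu')$.

By \eqref{M}, the body $L$ minimises $\J_{\mu'}$. Since $\Phi_q$ is rotation invariant, $\J_{\mu_j'}(\Om)$ is an average of values of $\J_{\mu'}$ at rotations of $\Om$. Hence $\J_{\mu'_j}\ge\J_{\mu'}(L)$.

Take smooth, uniformly convex bodies $\Om_0^j\to\Om_0$ and apply \eqref{smoothrate} to the flows with data $\mu_j$:
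$$H\big(\mu_j|C_q(\Om^j(\tau))\big)\le H(\mu|\mu')+\frac{\J_{\mu'_j}(\Om_0^j)-\J_{\mu'}(L)}\tau .$$
Lemma \ref{existence} and the lower semicontinuity of $H$ now give \eqref{rate}.

Restarting the flow at a time $\tau_0$ and choosing $L=\Om(\tau_0)$ in \eqref{rate} proves the monotonicity. Letting $\tau\to\infty$ with $L$ fixed identifies the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
(i) Let $\theta$ be the function equal to $\theta_i$ on $E_i\setminus E_{i-1}$, so that $\mu=\theta\tilde\mu$ and
$$\theta=\theta_m+\sum_{i<m}(\theta_i-\theta_{i+1})\,1_{E_i}.$$
Let $\gamma=C_q(\Om)$ for any symmetric $\Om$. By Lemma \ref{split}(a) and \eqref{masses}, $\gamma(E_i)\le\tilde\mu(E_i)$. Hence $\int\theta\,d\gamma\le\int\theta\,d\tilde\mu=1$. With $\log a\ge2(1-a^{-1/2})$ we obtain
\begin{equation}\label{pyth}
H(\mu|\gamma)-H(\mu|\tilde\mu)=\int\log\frac{d\mu}{\theta\,d\gamma}\,d\mu\ge\int\big(\sqrt{d\mu}-\sqrt{\theta\,d\gamma}\big)^2 ,
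\end{equation}
where the last expression is the squared Hellinger distance between $\mu$ and $\theta\gamma$.

On the other hand, by \eqref{semistable} and (F2), the measure $(1-\eps)\tilde\mu+\eps\sigma$ equals $C_q(L)$ for some symmetric $L$. For this body
$$H(\mu|C_q(L))\le H(\mu|\tilde\mu)-\log(1-\eps).$$
So the infimum in Theorem \ref{thmB} is $H(\mu|\tilde\mu)=\sum_i\frac{q_i}q\theta_i\log\theta_i$. By that theorem and \eqref{pyth}, $\theta\,C_q(\Om(\tau))\to\mu$ in total variation. Since $\theta\ge\theta_m>0$, this proves (i).

(iii) By (i), Lemma \ref{compact} applies along every sequence $\tau_j\to\infty$. So the infimum over $A\in\mathcal A$ of the distance from $A\Om(\tau)$ to the set of products tends to zero. Choose $A_\tau$ which nearly attains it.

(ii) Let $\omega\subset E_i\setminus E_{i-1}$ have positive $\mu$-measure. By (i) and Lemma \ref{decay} with $a=\theta_i$, there is for each $\tau$ a point of $\omega$ at which
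\begin{equation}\label{upper}
\log u(\cdot,\tau)\le-(\theta_i-o(1))\tau .
\end{equation}
The support of $\mu_i$ spans $G_i$. We can therefore choose $\dim G_i$ small sets $\omega$ such that any selection of one point from each projects to a uniformly independent basis of $G_i$. Every unit vector of $E_i$ is then a combination, with bounded coefficients, of these points and a vector of $E_{i-1}$. The function $u$ is even and sublinear, and $\theta_{i-1}\ge\theta_i$. By induction on $i$, \eqref{upper} holds uniformly on $E_i\cap\S^n$.

Let $\lambda_i=\lambda_i(\tau)$ be the scalar by which $A_\tau^{-T}$ acts on $E_i/E_{i-1}$. For large $\tau$ the bodies $A_\tau\Om(\tau)$ lie between two fixed balls. Hence
\begin{equation}\label{lower}
u(x,\tau)\ge c\,|A_\tau^{-T}x|\ge c\,\lambda_i|P_ix|\qquad\text{for }x\in E_i,
\end{equation}
and $|\Om(\tau)|\le C\prod\lambda_i^{\dim G_i}$. From \eqref{upper} and \eqref{lower} we get $\log\lambda_i\le-(\theta_i-o(1))\tau$. From \eqref{Phi}, \eqref{far} and $\max r\ge c\lambda_m$ we get
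$$e^{-q\tau}W_q(\Om_0)\le C\prod_i\lambda_i^{q_i}.$$
Since $\sum q_i\theta_i=q$, these bounds force $\tau^{-1}\log\lambda_i\to-\theta_i$ for each $i$. Now (ii) follows from \eqref{upper} and \eqref{lower}.
\end{proof}

\section{Proofs of Theorems \ref{thmD} and \ref{thmA}}

\begin{proof}[Proof of Theorem \ref{thmD}]
The functional $Q_s$ is upper semicontinuous on the compact space of closed convex cones. Let $g^*(s)$ be its maximum over $\Gamma\ne\{0\}$. Its maximum over all cones is then $g(s)=\max\{g^*(s),0\}$. By (A), a maximiser either equals $\{0\}$ or has nonempty interior. Put $\psi_t=-t^{-1}\log r(\cdot,t)$.

{\it Step 1: a lower bound.} If $y\in\Gamma\cap\p\Om_t$ has normal $x$, then $y\cdot x>0$, so $x\notin\Gamma^\circ$. By Definition \ref{defn},
$$\int_\Gamma\log\frac{r(\cdot,0)}{r(\cdot,t)}\,d\sigma=\rho\big(\Gamma\cap(\Om_0\setminus\Om_t)\big)\le t\,\big(1-\mu(\Gamma^\circ)\big).$$
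Therefore
\begin{equation}\label{low0}
\liminf_{t\to\infty}\int_\Gamma(s-\psi_t)\,d\sigma\ge Q_s(\Gamma).
\end{equation}

{\it Step 2: an upper bound.} For a closed set $Z\subset\S^n$ let $Z^\eps$ be the set of $x\in\S^n$ with $x\cdot\xi>\eps$ for some $\xi\in Z$. Put
$$g_\eps(s)=\sup_{Z\ne\emptyset}\big(s\,\sigma(Z)-\mu(Z^\eps)\big).$$
Suppose $Z_j\to Z$ and $\eps_j\to0$, and let $\Gamma$ be the closed convex cone generated by $Z$. Then $\limsup\sigma(Z_j)\le\sigma(\Gamma)$ and $\liminf\mu(Z_j^{\eps_j})\ge1-\mu(\Gamma^\circ)$. Hence $\limsup_{\eps\to0}g_\eps(s)\le g^*(s)$.

For $M>0$ define
$$\Theta(a)=\frac1M\int_0^M(a-b)_+\,db,\qquad I(t)=\int\Theta(\log r+st)\,d\sigma .$$
For a smooth solution, $\p_t\log r=-z\circ\nu$, the Gauss map sends $(z\circ\nu)\sigma$ to $\mu$, and $r\ge u\circ\nu$. As $\Theta'$ is non-decreasing,
$$I'(t)\le s\int\Theta'(\log r+st)\,d\sigma-\int\Theta'(\log u+st)\,d\mu .$$
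After integration in $t$, this holds for every solution by Lemma \ref{existence}. The right hand side equals
$$\frac1M\int_0^M\Big(s\,\sigma\{r>e^{b-st}\}-\mu\{u>e^{b-st}\}\Big)db .$$
Let $Z_b=\{r\ge e^{b-st}\}$ and $\ell=\log(1/\eps)$, where $0<\eps<1$. Then $Z_b^\eps\subset\{u>e^{b-\ell-st}\}$. Shifting $b$ by $\ell$ in the second term, we obtain
\begin{equation}\label{up0}
I(t)-I(0)\le\int_0^t\frac1M\int_0^M\big(s\,\sigma(Z_b)-\mu(Z_b^\eps)\big)\,db\,dt'+\frac{\ell\,t}M ,
\end{equation}
where $Z_b$ is taken at time $t'$. The integrand is at most $\max\{g_\eps(s),0\}$, and $\Theta(a)\ge a_+-M$. Letting $t\to\infty$, then $M\to\infty$, then $\eps\to0$, we find
\begin{equation}\label{up1}
\limsup_{t\to\infty}\int(s-\psi_t)_+\,d\sigma\le g(s).
\end{equation}

{\it Step 3: convergence.} Let $\Gamma$ maximise $Q_s$. Subtracting \eqref{low0} from \eqref{up1} gives
\begin{equation}\label{sep}
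\int_\Gamma(\psi_t-s)_+\,d\sigma+\int_{\S^n\setminus\Gamma}(s-\psi_t)_+\,d\sigma\to0 .
\end{equation}
If $\Gamma'$ maximises $Q_{s'}$ with $s'>s$, then \eqref{sep} for both cones forces $\sigma(\Gamma\setminus\Gamma')=0$, so $\Gamma\subset\Gamma'$. The limits of maximisers as $s'\uparrow s$ and as $s'\downarrow s$ maximise $Q_s$, and every maximiser of $Q_s$ lies between them. These two limits coincide unless the monotone function $s'\mapsto\sigma(\Gamma')$ jumps at $s$. This proves uniqueness for all but countably many $s$.

Suppose the maximiser $\Gamma_s$ is unique. Applying \eqref{sep} for $s'$ near $s$, we see that $e^{st}r\to\infty$ in measure on $\Gamma_s$, and $e^{st}r\to0$ in measure on its complement. So any local Hausdorff limit $\Om_\infty$ of $e^{st}\Om_t$ contains $\Gamma_s$, and $\Om_\infty\setminus\Gamma_s$ has no interior. If $\Gamma_s\ne\{0\}$, convexity gives $\Om_\infty=\Gamma_s$.

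If $\Gamma_s=\{0\}$, then $g^*(s)<0$. Choose $s'>s$, $\eps$ and $c>0$ with $g_\eps(s')\le-c$, and use \eqref{up0} with $s'$ in place of $s$. At the times $t'$ when $\max r\ge e^{M-s't'}$, all the sets $Z_b$ are nonempty and the integrand is at most $-c$. At all other times it is at most $0$. Since $I\ge0$, times of the first kind occupy at most $(I(0)+\ell t/M)/c$ of $[0,t]$. Given $\eta>0$, take $M$ with $\ell/(cM)<\eta$. For large $t$ the interval $[(1-\eta)t,t]$ then contains a time of the second kind. As $r$ decreases, $\max r(\cdot,t)\le e^{M-s'(1-\eta)t}$. For small $\eta$ this gives $e^{st}\Om_t\to\{0\}$.

Finally, $\{0\}$ maximises $Q_s$ exactly when $s\le\theta_-$, and $\R^N$ does so exactly when $s\ge\theta_+$. Hence $t^{-1}\log\max r\to-\theta_-$ and $t^{-1}\log\min r\to-\theta_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Existence, uniqueness and continuous dependence are Lemma \ref{existence}. By \eqref{Phi}, $\Phi_q$ is constant along $e^\tau\Om(\tau)$. As in the proof of Lemma \ref{existence}, it follows that these bodies contain a fixed ball about the origin as soon as they are bounded.

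Suppose first that they are bounded. If $q>0$, Theorem \ref{thmC}(ii) shows that all $\theta_i$ equal $1$. So $\tilde\mu=\mu$, and every limit solves \eqref{mink} by Theorem \ref{thmC}(i). If $q=0$, the last line of the previous proof gives $\theta_-=1$, that is, $Q_1\le0$. Then $(1-\eps)\mu+\eps\sigma$ satisfies the condition in (F1), so the infimum in Theorem \ref{thmB} is zero. Again every limit solves \eqref{mink}.

Conversely, let $L$ solve \eqref{mink}. We show that $e^\tau\Om(\tau)$ is bounded.

Case (i): $q=0$. For each $c>0$ the family $ce^{-t}L$ is a solution. Indeed, one can take for $\pi$ the image of $\sigma\times dt$ under $(\xi,t)\mapsto(ce^{-t}r_L(\xi)\xi,\nu_L(\xi),t)$. Lemma \ref{comparison} gives the bound.

Case (ii): $0<q<N$. By (F2) we have $m=1$. So the maps in Theorem \ref{thmC}(iii) are dilations, and the bound follows from \eqref{Phi}.

Case (iii): $q=N$. Each subspace $F_i$ in (F2) can be chosen as the first member $E_1$ of the flag. By Theorem \ref{thmC}(iii), the ratio of the maximum to the minimum of $u(\cdot,\tau)$ on $F_i\cap\S^n$ is then bounded. Lemma \ref{split}(a) gives $C_N(\Om(\tau),F_i)\le\mu(F_i)$. So Lemma \ref{decay}, with $\omega=F_i\cap\S^n$ and $a=1$, shows that the minimum is at most $Ce^{-\tau}$. The subspaces $F_i$ span $\R^N$, and the bound follows.

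If $q<N$, the solution of \eqref{mink} is unique up to dilation, by (F1) and Lemma \ref{minkowski}. The value of $\Phi_q$ fixes the dilation. Hence $e^\tau\Om(\tau)$ converges.
\end{proof}

\end{document}
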